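\documentclass[10pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,stmaryrd}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bA}{\mathbf A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\oM}{\overline M}
\newcommand{\gp}{\mathrm{gp}}
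\newcommand{\reg}{\mathrm{reg}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\lb}{\llbracket}
\newcommand{\rb}{\rrbracket}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\trdeg}{tr.deg}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title{Relative desingularization of quasi-excellent morphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define quasi-excellent morphisms by relative versions of Grothendieck's conditions J-2 and G. In characteristic zero we prove that they admit relative desingularization and principalization after a blow up of the base, compatibly with base changes and logarithmically regular morphisms. Unlike in the theorems of Abramovich, Temkin and W{\l}odarczyk, no derivations, embeddings or equidimensionality are assumed. The hypothesis is optimal: all ideals on the source of a logarithmically regular morphism can be principalized if and only if the morphism is quasi-excellent. It is vacuous precisely over semilocal bases of dimension at most one.
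\end{abstract}
\maketitle

\section{Introduction}
Throughout the paper, schemes and stacks are noetherian, quasi-excellent (qe) and of characteristic zero.

\subsection{Motivation}
The domain of validity of absolute desingularization is known exactly. Grothendieck showed that a scheme over which everything of finite type can be resolved is qe \cite[IV$_2$, 7.9.5]{EGA}, and Temkin proved the converse in characteristic zero \cite{T08}. A qe scheme may have no derivations, and need not embed in a regular scheme. Nevertheless, the weighted algorithm of \cite{ATW24,McQ} is now available in this generality, by work of McQuillan \cite{McQ}, Temkin \cite{T25a,T25b} and W{\l}odarczyk \cite{W26}.

For a morphism $Z\to B$ the aim is logarithmic regularity after modifying the source and the target. For varieties this is due to Abramovich and Karu \cite{AK}. Abramovich, Temkin and W{\l}odarczyk \cite{ATW} found a method which commutes with base change, and which reaches beyond morphisms of finite type. It asks that $Z$ be formally equidimensional and locally embeddable in a logarithmically regular $B$-scheme with enough derivations. If $\dim B>1$, the derivations must moreover be abundant. Later, a weighted version was obtained in \cite{ABTW}, and the modification of the base was made functorial for proper morphisms in \cite{ATW25}. These works rely on derivations as well.

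This leaves a basic question: which morphisms of qe schemes can be resolved? For regular morphisms coming from formal geometry, principalization is left open in \cite[\S9.2]{ATW}. We answer the question by proving relative versions of the theorems of both Temkin and Grothendieck.

\subsection{Statement of main results}

\subsubsection{Quasi-excellent morphisms}
The base $B$ is always logarithmically regular. Given $g\colon Z\to B$, let $W\subseteq Z$ be an integral closed subscheme and $V$ the closure of its image. Roughly speaking, $g$ is \emph{quasi-excellent} if the following hold for all $W$, also after generically \'etale base changes.
\begin{itemize}
\item[(J)] The morphism $W\to V$ is regular on a non-empty open subset of $W$.
\item[(G)] Along any dominant formal arc in $W$, vector fields on $V$ lift to $W$ with a pole of finite order.
\end{itemize}
The precise definition is in \S\ref{defsec}. Morphisms of finite type are qe, and so is every morphism to the spectrum of a field or of a discrete valuation ring.

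\subsubsection{Principalization}
A \emph{principalization method} receives a logarithmically regular morphism $f\colon X\to B$ and an ideal $\cI\subseteq\cO_X$. It either fails, or returns a sequence $X_n\to\dots\to X_0=X$ of blow ups of weighted submonomial centers (\S\ref{centersec}) supported over $V(\cI)$, such that all $X_i\to B$ are logarithmically regular and $\cI\cO_{X_n}$ is invertible and monomial.

\begin{theorem}[Principalization]\label{princth}
There is a principalization method $\cF$ with the following properties.

(i) Existence: if $V(\cI)\to B$ is qe, then $\cF$ succeeds after base change by a suitable blow up $B'\to B$. If $B$ is a scheme, this blow up can be taken logarithmically \'etale outside $\overline{f(V(\cI))}$.

(ii) Base change: suppose that $\cF(f,\cI)$ succeeds, $B'\to B$ is any morphism with $B'$ logarithmically regular, and $X'=X\times_BB'$ is noetherian and qe. Then $\cF$ succeeds on $\cI\cO_{X'}$ and returns the pullback of $\cF(f,\cI)$, with the empty centers omitted.

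(iii) Functoriality: the same holds for any logarithmically regular $X'\to X$.

(iv) Re-embedding: let $X\subseteq\overline X$ be a strict closed immersion of pure codimension, with $\overline X\to B$ logarithmically regular. The centers for the preimage of $\cI$ in $\cO_{\overline X}$ are obtained from those for $\cI$ by adjoining the equations of $X_i$ with exponent one.
\end{theorem}

\subsubsection{Desingularization}
For $g\colon Z\to B$ let $Z_\reg$ be the locus where $g$ is logarithmically regular. A \emph{desingularization method} receives an arbitrary $g$. It either fails, or returns a proper morphism $Z_\res\to Z$ such that:
\begin{itemize}
\item $Z_\res\to B$ is logarithmically regular;
\item $Z_\reg$ is open, and its preimage is dense in $Z_\res$ and isomorphic to it;
\item the relative stabilizers are finite diagonalizable, and act trivially on the stalks of $\oM_{Z_\res}$.
\end{itemize}
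Thus $Z_\res\to Z$ is a modification when $g$ is generically logarithmically regular.

\begin{theorem}[Relative desingularization]\label{desingth}
There is a desingularization method $\cR$ with the following properties.

(i) Existence: if $g$ is qe, then $\cR$ succeeds after base change by a suitable blow up $B'\to B$. If $B$ is a scheme, this blow up can be taken logarithmically \'etale outside $\overline{g(Z\smallsetminus Z_\reg)}$.

(ii) Base change: suppose that $\cR(g)$ succeeds, $B'\to B$ is any morphism with $B'$ logarithmically regular, and $Z'=Z\times_BB'$ is noetherian and qe. Then $\cR$ succeeds on $Z'$, and $Z'_\res=Z_\res\times_ZZ'$.

(iii) Functoriality: the same holds for any logarithmically regular $Z'\to Z$.
\end{theorem}

The relative destackification of \cite[Appendix A]{ATW} applies to $Z_\res\to Z$ if a representable modification is wanted.

\subsubsection{Necessity}
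No other algorithm, functorial or not, principalizes all ideals for a larger class of morphisms.

\begin{theorem}\label{necth}
For a logarithmically regular morphism of schemes $f\colon X\to B$ the following are equivalent.

(a) $f$ is qe.

(b) For every ideal $\cI$, the method $\cF$ succeeds after a blow up of $B$.

(c) For every ideal $\cI$ with nowhere dense zero locus, there are a blow up $B'\to B$ and a proper birational morphism of logarithmic stacks $X'\to X\times_BB'$ such that $X'\to B'$ is logarithmically regular and $\cI\cO_{X'}$ is monomial.
\end{theorem}

\subsubsection{Bases of small dimension}
We also determine when no hypothesis is needed, and settle the case of power series rings.

\begin{theorem}\label{baseth}
(i) Let $B$ be a logarithmically regular scheme. If $B$ is semilocal of dimension at most one, then every morphism $Z\to B$ is qe. For any other $B$ there is a generically logarithmically regular $Z\to B$ which does not become logarithmically regular after any modifications of $Z$ and $B$.

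(ii) Let $k$ be algebraically closed and $m\ge1$. The conditions of Theorem~\ref{necth} hold for
$$\Spec k\lb x_1,\dots,x_n,y_1,\dots,y_m\rb\longrightarrow\Spec k\lb x_1,\dots,x_n\rb$$
if and only if $n\le2$.
\end{theorem}

In particular, let $B$ be the spectrum of a discrete valuation ring with the logarithmic structure of its closed point. It has no non-trivial blow ups, so $\cF$ and $\cR$ never fail over $B$.

\begin{remark}
We compare these results with \cite[Theorems 1.2.6 and 1.2.12]{ATW}.

(i) If $\dim B\le1$, then (G) is automatic, and only the openness condition (J) remains. In any dimension, derivations which are abundant uniformly on open sets imply both conditions. See Proposition~\ref{exprop}.

(ii) Uniformity matters. If abundance is required only stalk by stalk, as in the wording of \cite[\S2.5]{ATW}, then principalization can fail; see Example~\ref{arcex}. This does not affect the results of \cite{ATW} that we use.

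(iii) Our centers are weighted, so $\cF$ is not the algorithm of \cite{ATW}, and we do not claim that unweighted Kummer centers suffice in our generality. As in \cite{ATW}, the blow up of the base involves choices.
\end{remark}

\subsection{Methods}

\subsubsection{The formal theory}
We use the invariant of \cite{ATW24,McQ}, computed on logarithmic fibers. The centers are those of Quek \cite{Quek}, whose relative forms appear in \cite{ABTW,ATW25}. The presentation of blow ups by cobordisms, the replacement lemma, and the idea of deriving uniqueness from admissibility come from \cite{W23}. Our contact systems are a relative variant of Tschirnhaus coordinates, cf.\ \cite{T25b}. We include proofs in the form needed here.

\subsubsection{Transforms without an ambient space}
Strict transforms do not commute with base change, and controlled transforms normally require an embedding. We construct the controlled transform of $Z$ intrinsically: it is cut out of the total transform by the annihilator of a power of the exceptional equation.

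\subsubsection{Algebraization}
In the absolute case one descends a formal center by induction on the punctured spectrum, and then spreads it out. We follow this pattern, and our use of initial forms and our termination argument are close to those of \cite{T25b,W26}. The relative case has a new difficulty. The formal center exists only after a formal ideal on the base has been monomialized, and this ideal may be transcendental. The main point of the paper, Proposition~\ref{keyprop}, is that (G) makes its integral closure monomial on the punctured spectrum. What remains is an open ideal, to which the monomialization theorem of \cite{ATW} applies in finite type.

\subsection{Conventions}
Stacks are Deligne--Mumford, logarithmic structures are fs, and fiber products are saturated. Local arguments take place in the \'etale topology. A \emph{blow up} $B'\to B$ is a morphism of logarithmically regular stacks whose underlying morphism is a blow up with nowhere dense center; the logarithmic structure may grow. A morphism $Z'\to Z$ over $B'\to B$ is a \emph{regular square} if $B'$ is logarithmically regular, $Z\times_BB'$ is noetherian and qe, and $Z'\to Z\times_BB'$ is logarithmically regular. Parts (ii) and (iii) of Theorems \ref{princth} and \ref{desingth} assert compatibility with regular squares. References to \cite{ATW} are to its first arXiv version.

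\setcounter{tocdepth}{1}
\tableofcontents

\section{Quasi-excellent morphisms}

\subsection{Recollections}

\subsubsection{Regular homomorphisms}\label{regsec}
By \cite{An}, a local homomorphism $A\to A'$ of qe rings is regular if and only if it is flat with regular closed fiber. In this case $\wh A'=(\wh A\,\wh\otimes_kl)\lb y\rb$ for compatible coefficient fields $k\subseteq l$. Hence the map on cotangent spaces is injective, and any derivation of $A$ into a complete local $A'$-algebra extends to $A'$. Any local homomorphism $A\to C$ with $C$ complete factors as $A\to R\twoheadrightarrow C$, with $R$ complete and $A\to R$ regular.

\subsubsection{Charts}\label{chartsec}
For the following see \cite[\S\S2.1--2.4]{ATW} and \cite{MT}. Write $\bA_P=\Spec\QQ[P]$. A \emph{chart} of $g\colon Z\to B$ is a strict morphism $Z\to S=B\times_{\bA_P}\bA_M$, defined \'etale locally, with $P^\gp\to M^\gp$ injective. So $S\to B$ is logarithmically smooth. The chart is \emph{neat} at $z$ if the elements of $M$ invertible at $z$ lie in $P^\gp$. It is then neat on a dense open subset of $\overline{\{z\}}$. Neat charts exist, and charts extend \'etale locally from strict closed subschemes. If $Z\to S$ is regular at $z$, then $g$ is logarithmically regular at $z$. The converse holds for neat charts.

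Suppose that the chart is neat at $z$, and set $B_1=B\times_{\bA_P}\bA_{M\cap P^\gp}$, which is logarithmically \'etale over $B$. Let $p\in S$ and $b_1\in B_1$ be the images of $z$. Then $k(p)=k(b_1)$, and $\fm_p$ is generated by $\fm_{b_1}$ and monomials.

\subsubsection{Logarithmic fibers}\label{fibsec}
The group $\Hom(M^\gp/P^\gp,\Gm)$ acts on $S$. The reduced closure $O$ of the orbit of $p$ is regular at $p$, and equals $\overline{\{p\}}$ for a neat chart. Let $F_z$ be the strictly local ring of $Z\times_SO$ at $z$. This is the local ring of the \emph{logarithmic fiber}, and it does not depend on the chart. By \S\ref{chartsec}, logarithmic $B$-derivations preserve the kernel of $\cO_z\to F_z$.

If $g$ is logarithmically regular, then $F_z$ is regular. We call $t=(t_1,\dots,t_k)$ \emph{parameters} at $z$ if they map to part of a regular system of parameters of $F_z$. Functions vanishing at $z$ are parameters if $Z\to S\times\bA^k$ is regular at $z$, and the converse holds for neat charts. Hence parameters remain parameters at all generizations where they vanish.

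\begin{lemma}\label{squarelem}
In a regular square, let $z'$ lie over $z$ and let $S$ be a neat chart at $z$. There is a chart $S'$ of $Z'\to B'$ over $S$ such that $Z'\to Z\times_SS'$ is regular at $z'$. The homomorphism $F_z\to F_{z'}$ is regular.
\end{lemma}
\begin{proof}
Push the chart out along $B'\to B$, and compose it with a neat chart of $Z'\to Z\times_BB'$. The morphism $S'\to S$ is equivariant, so the orbit closure $O'$ maps to $\overline{\{p\}}$, and $\cO_{O',p'}$ is a regular $k(p)$-algebra. Therefore $Z'\times_{S'}O'\to Z\times_SO'\to Z\times_SO$ is a composition of morphisms regular at the given points.
\end{proof}

\subsubsection{Results on stable ideals}
Apart from foundations, we use two results of \cite{ATW}.

\begin{proposition}[{\cite[Proposition 3.4.3]{ATW}}]\label{stableprop}
Let $A$ be a complete local ring with an algebraically closed coefficient field $k$. An ideal of $(A\,\wh\otimes_kl)\lb y_1,\dots,y_n\rb$ stable under all $A$-derivations is extended from $A$.
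\end{proposition}

\begin{theorem}[{\cite[Theorems 3.6.13 and 1.2.3]{ATW}}]\label{monomth}
Let $S\to B$ be logarithmically smooth, and let $\fe\subseteq\cO_S$ be a coherent ideal stable under logarithmic $B$-derivations. There is a blow up $B'\to B$ such that $\fe\cO_{S\times_BB'}$ is monomial. If $B$ is a scheme, it can be taken logarithmically \'etale outside the closure of the image of $V(\fe)$.
\end{theorem}

\subsection{The definition}\label{defsec}

\subsubsection{Pairs and arcs}
Let $g\colon Z\to B$ be a morphism of schemes. A \emph{pair} $L/E$ over $g$ consists of a point $z\in Z$, a finitely generated extension $L$ of $k(z)$, and a subfield $E\subseteq L$ which is a finitely generated extension of $k(g(z))$. A \emph{model} of the pair is a dominant morphism $W\to V$ over $g$, where $W$ and $V$ are integral, of finite type over $Z$ and $B$, with function fields $L$ and $E$.

The letter $D$ always denotes a complete discrete valuation ring, with fraction field $K$. An \emph{arc} of the pair is a morphism $\Spec D\to Z$ with a compatible embedding $L\subseteq K$. A derivation $L\to K$ is \emph{bounded} if it takes the local ring of $Z$ at the center of the arc into a fractional ideal of $D$. Bounded derivations $E\to K$ are defined in the same way, using $B$. The pair is \emph{qe} if:
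\begin{itemize}
\item[(J)] some model $W\to V$ is a regular morphism;
\item[(G)] for every arc, every bounded derivation $E\to K$ extends to a bounded derivation $L\to K$.
\end{itemize}
To check (G) we may enlarge $K$ to a complete discretely valued field $K'$, since there is a bounded $K$-linear retraction $K'\to K$.

\begin{lemma}\label{pairlem}
(i) If $L'/L$ is finitely generated, then $L/E$ is qe if and only if $L'/E$ is.

(ii) Let $E\subseteq E'\subseteq L$. If $L/E'$ is qe, so is $L/E$. The converse holds if $E'/E$ is finite.
\end{lemma}
\begin{proof}
For (J), use generic smoothness and the descent of regularity along smooth covers. For (G), derivations extend along any field extension, and do so uniquely along a finite one. Moreover, an arc of $L$ extends to $L'$ after enlarging $K$.
\end{proof}

\subsubsection{Morphisms}
A \emph{test square} for a morphism $g\colon Z\to B$ of logarithmic schemes is a morphism of logarithmic schemes $Z_1\to B_1$ over $g$ such that $Z_1\to Z$ and $B_1\to B$ are of finite type, and $B_1$ is logarithmically regular and generically \'etale over $B$. We say that $g$ is \emph{quasi-excellent} if, for every test square and every $z_1\in Z_1$ with image $b_1\in B_1$, the pair $k(z_1)/k(b_1)$ is qe.

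In this case each $Z_1\to B_1$ is qe as well, because adjoining finitely many elements to a ring does not affect boundedness. A morphism of stacks is \emph{qe} if it lifts to a qe morphism between \'etale covers by schemes. The class is preserved by blow ups of $B$, and by composing with morphisms $Z_1\to Z$ of finite type. By \S\ref{chartsec},
\begin{equation}\label{neatqe}
\text{if $g$ is qe and $Z\to S$ is neat at $z$, then the pair $k(z)/k(p)$ is qe.}
\end{equation}

\subsection{Openness and bounded derivations}
Condition (J) is used through the first lemma below, and (G) together with the other two.

\begin{lemma}\label{spreadlem}
Let $Y\to T$ be regular at $y$. Let $W=\overline{\{y\}}$, let $V$ be the closure of its image, and assume that $W\to V$ is regular on a dense open subset. Then $Y\to T$ is regular at all points of a dense open subset of $W$.
\end{lemma}
\begin{proof}
Using a regular system of parameters of the fiber, replace $T$ by $T\times\bA^n$ and $V$ by $V\times0$. After shrinking, $W=Y\times_TV$. Consider the surjection of finitely generated $\cO_W$-algebras $\gr_V(\cO_T)\otimes_{\cO_V}\cO_W\to\gr_W(\cO_Y)$. It is bijective at $y$, hence on a dense open subset, on which we may take $W\to V$ to be regular. At its points $Y\to T$ is flat by the local criterion \cite[Theorem 22.3]{Mat}, and has the same fibers as $W\to V$.
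\end{proof}

\begin{lemma}\label{tangentlem}
Let $R\to D$ be a local homomorphism. Let $A$ be a local ring essentially of finite type over $R$, whose residue field is embedded in $K$ over $R$. If $y_1,\dots,y_c$ are independent in $\fm_A/\fm_A^2$, there are derivations $\theta_1,\dots,\theta_c\colon A\to K$ which are dual to $y$ and bounded on $R$.
\end{lemma}
\begin{proof}
Realize $A$ as a local ring of a projective $R$-scheme. The arc lifts to this scheme, so we may assume that $A$ is the localization of $R$ at the kernel of $R\to D$. As $R\to\wh R$ is regular, the $y_i$ remain independent at the kernel of $\wh R\to D$. Write $\wh R=l\lb u\rb/\fa$, and let $\fp$ be the kernel of $l\lb u\rb\to D$. By the Jacobian criterion for power series rings \cite[Theorem 30.10]{Mat}, every $K$-valued functional on the cotangent space at $\fp$ comes from a $K$-linear combination of derivations of $l\lb u\rb$. Choose functionals which kill $\fa$ and are dual to $y$.
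\end{proof}

\begin{lemma}\label{denselem}
Let $R$ be complete local, and let $\Spec R\to B$ be logarithmically regular, with a neat chart and parameters $t$ at the closed point. Let $R\to D$ be local. Every bounded logarithmic $B$-derivation $R\to K$ killing $t$ is a pointwise convergent sum $\sum\lambda_i\delta_i$, where $\lambda_i\in K$ and the $\delta_i$ are logarithmic $B$-derivations of $R$ killing $t$.
\end{lemma}
\begin{proof}
The module $\Omega$ of logarithmic differentials is an extension of $\Omega_{R/S}$ by a free module. It is flat, since $R$ is regular over $S$. Hence its completion is the completion of the free module on any lift of a basis of $\Omega/\fm_R\Omega$. Include the $dt_j$ in this basis, and let the $\delta_i$ be the coordinate functionals of the other basis elements.
\end{proof}

\subsection{Examples}

\begin{proposition}\label{exprop}
A morphism of logarithmic schemes $Z\to B$ is qe in each of the following cases.

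(i) It is of finite type.

(ii) $\dim B\le1$ and (J) holds for the pairs coming from test squares. The latter is automatic if $B$ is also semilocal.

(iii) $B=\Spec k\lb x_1,x_2\rb$ with $k$ algebraically closed, and $Z$ is of finite type over a complete local ring $A$, where $k\lb x_1,x_2\rb\to A$ is local.

(iv) The underlying morphism factors as $Z\to X\to S\to B$, where the outer morphisms are of finite type, $X\to S$ is regular, and the global $S$-derivations of $X$ separate the elements of $\Omega_{X/S}\otimes k(x)$ for every $x\in X$.
\end{proposition}
\begin{proof}
Case (i) follows from generic smoothness, since any extension of a bounded derivation is bounded.

We claim that (G) holds for an arc whenever $O=E\cap D$ is essentially of finite type over $B$. A bounded derivation $\theta$ is then bounded on $O$, and so extends to $\wh O$. This ring is a field $k_0$ or a ring $k_0\lb\varpi\rb$. Write $D=l\lb\pi\rb$ with $l\supseteq k_0$. Extend $\theta|_{k_0}$ to a bounded derivation of $l$, and then coefficientwise to $K$. In the second case, add a multiple of $\partial_\pi$ to obtain the right value on $\varpi$. This proves the claim.

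(ii) Here $E$ is finite over a residue field of $B$. So $O$ is a localization of a finite algebra, and the claim applies. If $B$ is semilocal, then $\Spec E$ is of finite type over $B$, and (J) holds because $Z$ is qe.

(iii) By the dimension inequality for $B_1\to B$, either $E$ is finite over a residue field of $B$, or it has transcendence degree one over the residue field of the closed point. So the claim applies unless the arc dominates $B$ and is centered at its closed point. In that case we may take $E=k(B)$ and, after enlarging $K$, assume that $x_1=\pi^n$ and $x_2=\sum c_i\pi^i$ with $c_i\in l\supseteq k$. Since $k\lb x_1,x_2\rb\to D$ is injective, some $c_i$ is not in $k$, and so is transcendental over $k$. Hence some $k$-derivation of $l$, extended coefficientwise, kills $x_1$ but not $x_2$. Using it and $\partial_\pi$, we can give an extension of $\theta|_k$ any prescribed values on $x_1$ and $x_2$. This proves (G).

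For (J), present $A$ as a quotient of $R=l\lb x_1,x_2,u\rb$, and embed an affine model $W$ in $X_1=\Spec R\times_BV\times\bA^n$. Let $y$ be a regular system of parameters of $X_1$ at the generic point of $W$. Choose an arc centered at the closed point of $\Spec R$. Lemma~\ref{tangentlem} gives bounded derivations dual to $y$. By (G), we can make them $E$-linear by subtracting bounded derivations of $L$. By Lemma~\ref{denselem} there are then $V$-derivations $\delta_i$ of $X_1$ with $\det(\delta_iy_j)\ne0$ on $W$. Wherever this determinant is invertible and $y$ generates the ideal of $W$, the morphism $W\to V$ is regular.

(iv) By Lemma~\ref{pairlem} we may assume that $V$ lies over $S$. Embed $W$ in $X_1=X\times_SV\times\bA^n$ and choose $y$ as above. The derivations $\delta_i$ exist by hypothesis, which gives (J). For (G), choose $V$ so that the arc lifts to it. A bounded derivation of $E$ extends boundedly to $X_1$ by \S\ref{regsec}, and we correct the extension by the $\delta_i$ so that it kills $y$.
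\end{proof}

\section{Weighted centers and the invariant}

\subsection{Centers and blow ups}\label{centersec}

\subsubsection{Types}
A \emph{type} is a sequence $a=(a_1\le\dots\le a_k)$ of rational numbers $a_i\ge1$, where $k\ge0$. Types are ordered lexicographically after padding with $\infty$. Set $w_i=1/a_i$ and $|\alpha|=\sum\alpha_iw_i$ for $\alpha\in\NN^k$. Let $\ell$ be the least positive integer such that all $\ell w_i$ are integers.

\subsubsection{Centers}
Let $Z$ be a logarithmic scheme with a chart $M\to\cO_Z$, $q\mapsto u^q$. A \emph{precenter} $J=(t^a,Q)$ consists of a type, functions $t_1,\dots,t_k$, and a possibly empty polyhedron
$$Q=\operatorname{conv}(q_1,\dots,q_r)+\RR_{\ge0}M,\qquad q_j\in\QQ_{\ge0}M.$$
The stalk $Q_z$ is the image of $Q$ in $\oM_z^\gp\otimes\RR$. For $d>0$ let $Q_d$ be the ideal generated by the $u^q$ with $q\in dQ$, and put $Q_d=(1)$ for $d\le0$. Set
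$$J_d=\sum_\alpha t^\alpha Q_{d-|\alpha|}.$$
The \emph{support} of $J$ is the common zero locus of the $J_d$ with $d>0$. It consists of the points where $t=0$ and $0\notin Q_z$.

A \emph{center} on a stack consists of ideals $J_d$, together with a type and a polyhedron at each point of the support, which \'etale locally along the support come from a precenter. If $X\to B$ is logarithmically regular, a center on $X$ is \emph{submonomial} if the $t_i$ are parameters at every point of the support.

A completed logarithmically regular local ring has the form $l\lb\oM\rb\lb y\rb$, and there $h\in Q_d$ if and only if the Newton polyhedron of $h$ lies in $dQ$. So on a logarithmically regular scheme $Q_d$ is integrally closed, $Q_d\cap Q'_d=(Q\cap Q')_d$, and $h^n\in Q_{nd}$ implies $h\in Q_d$.

\subsubsection{Blow ups}
Let $M^+$ consist of the elements of $M^\gp\oplus\ZZ e$ lying in the cone spanned by $M$, $e$ and the $q_j-\ell e$. Put $s=u^e$. Form
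$$Z\times_{\bA_M\times\bA^k}(\bA_{M^+}\times\bA^k),\qquad t_i=s^{\ell w_i}t'_i,$$
with the chart $M^+$, and grade it by $\deg s=-1$ and $\deg t'_i=\ell w_i$. Let $Z^+$ be the open subscheme where some element of positive degree is invertible. Then $J_d\cO_{Z^+}\subseteq(s^{\ell d})$ whenever $\ell d\in\NN$. The morphism $[Z^+/\Gm]\to Z$ is pulled back from a stack theoretic Proj, so it is proper. It is an isomorphism off the support, and $s$ vanishes over the support.

The scheme $Z\times_{\bA_M}\bA_{M^+}$ represents, over $Z\times\bA_{\NN e}$, the condition that $\ell e$ rationally divides every $q_j$. Hence $Z^+$ does not depend on the chart, and commutes with every base change $Z'\to Z$. Define
$$\wt Z=V(\Ann(s^\ell))\subseteq Z^+,\qquad \Bl_J(Z)=[\wt Z/\Gm].$$
Suppose that $(\hat t^{\,a},Q)$ gives the same ideals. Then $\hat t_i\in J_{w_i}$ is $s^{\ell w_i}$ times a homogeneous function, which is unique modulo $\Ann(s^\ell)$ because $w_i\le1$. This gives a canonical equivariant isomorphism between the two schemes $\wt Z$. Therefore $\wt Z$ and $\Bl_J(Z)$ are defined for any center.

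The relative stabilizers are finite subgroups of $\Gm$. They act trivially on $\oM$, because monomials are homogeneous. Likewise, the stabilizers of a composition of $n$ blow ups lie in $\Gm^n$.

\begin{lemma}\label{blowlem}
If $J$ is a submonomial center on $X$, then $\wt X=X^+$, and $\Bl_J(X)\to B$ is logarithmically regular. The construction is compatible with regular squares.
\end{lemma}
\begin{proof}
Localize at a point of the support and take a neat chart. Then $X\to S\times\bA^k$ is regular. So $X^+$ is regular over $S\times_{\bA_M}\bA_{M^+}$, which is logarithmically smooth over $B$. In particular $s$ is not a zero divisor. Parameters pull back to parameters by Lemma~\ref{squarelem}.
\end{proof}

\begin{lemma}[Replacement]\label{replem}
Let $J=(t^a,Q)$ be submonomial at a point $x$ of its support. If $\hat t_i\in J_{w_i}$ are parameters at $x$, then $(\hat t^{\,a},Q)$ gives the same ideals at $x$.
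\end{lemma}
\begin{proof}
Call the new ideals $\hat J_d$; clearly $\hat J_d\subseteq J_d$. We prove $t_i\in\hat J_{w_i}$ by increasing induction on $w=w_i$. Write $J_w=(t_j:w_j\ge w)+\fa$, where $\fa$ is generated by the terms which involve only parameters of weight less than $w$. By induction $\fa\subseteq\hat J_w$. Also $\fa$ maps to zero in the cotangent space of $F_x$. So the matrix expressing $(\hat t_j)_{w_j\ge w}$ through $(t_j)_{w_j\ge w}$ modulo $\fa$ is invertible.
\end{proof}

\subsection{Contact systems}
In the rest of this section $X\to B$ is logarithmically regular and $\cI\subseteq\cO_X$ is an ideal. A submonomial center is \emph{$\cI$-admissible} if $\cI\subseteq J_1$. The \emph{controlled transform} is then $\wt\cI=s^{-\ell}\cI\cO_{\wt X}$.

\subsubsection{The definition}
A \emph{contact system} of type $a$ for $\cI$ consists of functions $t_1,\dots,t_k$, commuting logarithmic $B$-derivations $\partial_1,\dots,\partial_k$ dual to them, elements $f_j\in\cI$, and multi-indices $\alpha_j\in\NN^j\times0$, such that
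\begin{equation}\label{contact}
|\alpha_j|=1-w_j,\qquad \partial^{\alpha_j}f_j\in\cO_X^\times t_j+(t_1,\dots,t_{j-1}).
\end{equation}
Note that $t_j\in\cI$ whenever $w_j=1$. Contact systems pull back under base change and \'etale morphisms, and restrict to completed logarithmic fibers.

\begin{lemma}\label{existlem}
Let $X=\Spec R$, where $R$ is complete local with a neat chart at the closed point, and let $\cI\ne R$. Write $R=\Lambda\lb x_1,\dots,x_n\rb$ with $\Lambda=\wh\cO_{S,p}\wh\otimes l$. After a change of the coordinates $x$ there is a contact system with $t_j=x_j$ and $\partial_j=\partial/\partial x_j$, such that the image $\bar\cI$ of $\cI$ in $l\lb x\rb$ lies in $(t^\alpha:|\alpha|\ge1)$.
\end{lemma}
\begin{proof}
Put $w_0=1$. Suppose that \eqref{contact} holds for the indices below $j$, and that $\bar\cI$ has weight at least $1$ when $x_j,\dots,x_n$ are given the weight $w_{j-1}$. Consider the monomials $x^\beta x^\gamma$ occurring in $\bar\cI$, where $\beta$ involves $x_1,\dots,x_{j-1}$, $\gamma$ involves the other variables, and $|\beta|<1$. If there are none, stop.

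Otherwise let $w_j\le w_{j-1}$ be the maximum of $(1-|\beta|)/\deg\gamma$, which exists because there are finitely many $\beta$. Say it is attained in $f_j$, with $\deg\gamma=d$. Then $h=(\partial^\beta f_j)|_{x_1=\dots=x_{j-1}=0}$ has order $d$ in $l\lb x\rb$. After a linear change of $x_j,\dots,x_n$, the monomial $x_j^d$ occurs in its reduction. By Weierstrass preparation, $\partial_j^{d-1}h$ is a unit times $x_j-h_1(x_{j+1},\dots,x_n)$. Take this difference as the new $x_j$, which does not change $\partial_1,\dots,\partial_j$, and put $\alpha_j=(\beta,d-1)$. Both coordinate changes preserve the weight filtration of $l\lb x\rb$ in which $x_j,\dots,x_n$ have weight $w_j$. So the induction continues.
\end{proof}

\begin{lemma}\label{keylem}
Suppose that $\cI$ has a contact system of type $a$. Let $J=(\hat t^{\,\hat a},Q)$ be $\cI$-admissible at a point $x$ of its support, with $\hat a\ge a$. Then $\hat a=a$ and $J=(t^a,Q)$ at $x$.
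\end{lemma}
\begin{proof}
Suppose that $\hat w_i=w_i$ and $\hat t_i=t_i$ for $i<j$, where $j\le k$. Then $\hat w_j\le w_j$, a missing weight being $0$. For $i\le j$, the derivation $\partial_i$ kills $\hat t_1,\dots,\hat t_{i-1}$ and preserves monomial ideals, so $\partial_iJ_d\subseteq J_{d-\hat w_i}\subseteq J_{d-w_i}$. Hence $\partial^{\alpha_j}f_j\in J_{w_j}$, and $t_j\in J_{w_j}$ by \eqref{contact}.

In the cotangent space of $F_x$, the image of $J_{w_j}$ is spanned by the $\hat t_i$ with $\hat w_i\ge w_j$. The derivation $\partial_j$ shows that $t_j$ is independent of $t_1,\dots,t_{j-1}$ there. So $\hat w_j=w_j$, and by Lemma~\ref{replem} we can take $\hat t_j=t_j$. At the end $\hat a$ begins with $a$, and $\hat a\ge a$ forces equality.
\end{proof}

\subsection{The invariant}

\subsubsection{Ideals in regular rings}\label{invsec}
For a proper ideal $I$ of a regular local ring $A$, let $\inv(I)$ be the largest type $a$ such that $I\wh A\subseteq(t^\alpha:|\alpha|\ge1)$ for some parameters $t$ of $\wh A$. By the last two lemmas it exists, and it is the type produced by Lemma~\ref{existlem}. The unit ideal is given a value smaller than all types.

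Contact systems extend along $l\lb x\rb\to l'\lb x,y\rb$, so $\inv$ is preserved by regular local homomorphisms. By \eqref{contact}, the denominator of $a_j$ is bounded in terms of $a_1,\dots,a_{j-1}$. Hence the values of bounded length form a well ordered set.

For a local ring $C$ put $a(C)=\inv(I_1)$, where $\wh C=A_1/I_1$ is a minimal Cohen presentation. Its entries exceed $1$. The next lemma shows that $a(C)$ is well defined and is preserved by regular local homomorphisms.

\begin{lemma}\label{liftlem}
Let $A$ be complete regular local and let $\wh C\to A/I$ be a regular local homomorphism. There are a regular local homomorphism $A_0=l_0\lb y\rb\to A$ and an ideal $I_0\subset A_0$ such that $I=I_0A$ and $y$ generates the ideal $\fp\subset A$ of the closed fiber of $\wh C\to A/I$. Moreover $\inv(I)=(1^m,a(C))$, where $m$ is the dimension of the image of $I$ in $\fm_A/\fm_A^2$.
\end{lemma}
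\begin{proof}
Lift $A_1=l_0\lb y'\rb\to A/I$ to $A$. The elements $y'$ are independent in the cotangent space of $A/I$, and $A/\fp$ is regular. So they can be completed by elements $y''\subset I$ to parameters $y$ generating $\fp$. Put $A_0=A_1\lb y''\rb$ and $I_0=(I_1,y'')$. Then $A/I_0A\to A/I$ is a surjection of flat local $\wh C$-algebras with the same closed fiber, hence an isomorphism. Finally, a contact system for $I_0$ is obtained by putting $y''$ in front of one for $I_1$.
\end{proof}

\subsubsection{The relative invariant}
Set $\inv_\cI(x)=\inv(\cI F_x)$. This is compatible with regular squares by Lemma~\ref{squarelem}. If $\cI$ has a contact system of type $a$, then Lemma~\ref{keylem}, applied to $\wh F_x$, gives for every $x\in X$:
\begin{equation}\label{bound}
\inv_\cI(x)\le a,\ \text{ and equality implies }\ t(x)=0,\quad \cI F_x\subseteq(t^\alpha:|\alpha|\ge1).
\end{equation}
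Passing to completions and using Lemma~\ref{existlem}, we see that $\inv_\cI$ does not increase under generization.

\begin{lemma}\label{deglem}
Give the variables of $l\lb x\rb$ positive rational weights $w_i$. Suppose that $I$ has weight at least $1$, and let $I_0$ be generated by the components of weight $1$ of its elements. Then $\inv(I)\le\inv(I_0)$.
\end{lemma}
\begin{proof}
Let $n$ be a common denominator of the weights. Consider the ideal of $l\lb s,x\rb$ generated by the $s^{-n}f(s^{nw_i}x_i)$ with $f\in I$, over the base $\Spec l\lb s\rb$. Its invariant is $\inv(I_0)$ at the closed point, and $\inv(I)$ at the generization $(x)$.
\end{proof}

\subsection{Good centers}

\subsubsection{The definition}
An $\cI$-admissible center is \emph{good} at a point $x$ of its support if its type is $\inv_\cI(x)$, and $\inv_{\wt\cI}<\inv_\cI(x)$ at all points of $\wt X$ over $x$.

In the situation of Lemma~\ref{existlem} put $H=V(t)$, so that $R=\cO_H\lb t\rb$. Taylor expansion in $t$ shows that $(t^a,Q)$ is admissible if and only if
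\begin{equation}\label{taylor}
(\partial^\alpha f)|_H\in Q_{1-|\alpha|}\cO_H\qquad\text{for all }f\in\cI,\ |\alpha|<1.
\end{equation}
This criterion remains valid locally after base change, since the expansion and the retraction $X\to H$ pull back.

\begin{lemma}\label{uniquelem}
Two centers which are good at $x$ have the same ideals and polyhedra at $x$.
\end{lemma}
\begin{proof}
Pass to the completed strictly local ring, with the chart $M=\oM_x$. By Lemmas \ref{existlem} and \ref{keylem} the centers are $(t^a,Q)$ and $(t^a,Q')$. By \eqref{taylor}, $Q''=Q\cap Q'$ gives an admissible center too.

Suppose that $Q''\ne Q$. Choose a linear form $\lambda$, positive on $M\smallsetminus0$, with $\min_Q\lambda<\min_{Q''}\lambda$. Extend it by $\lambda(\ell e)=\min_Q\lambda$, so that it is non-negative on $M^+$. Consider the point of $\bA_{M^+}\times\bA^k$ where $t'=0$, and where $u^q$ is $1$ if $\lambda(q)=0$ and is $0$ otherwise. It lies over the origin, and some $q_j-\ell e$ has $\lambda=0$. So it yields a point $\wt x$ over $x$ on the blow up of $(t^a,Q)$. If $d=1-|\alpha|>0$ and $q\in dQ''$, then $u^q/s^{\ell d}$ is a monomial vanishing at $\wt x$. Hence $\wt\cI F_{\wt x}\subseteq(t'^\alpha:|\alpha|\ge1)$, contradicting goodness. Thus $Q=Q''$, and likewise $Q'=Q''$.
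\end{proof}

\subsubsection{The coefficient ideal}\label{coefsec}
Return to the situation of Lemma~\ref{existlem}. Let $\cD$ be the module of logarithmic $B$-derivations of $R$ killing $t$. It induces all logarithmic $B$-derivations of $\cO_H$. For $|\alpha|<1$, let $\fd_\alpha\subseteq\cO_H$ be the smallest $\cD$-stable ideal containing $(\partial^\alpha\cI)|_H$. Choose $N$ so that the exponents below are integers, and set
$$\fd=\sum_{|\alpha|<1}\fd_\alpha^{N/(1-|\alpha|)}.$$

Let $B'\to B$ be a blow up, and denote base changes by primes. Suppose that $(t^a,Q)$ is admissible locally on $X'$. Then $\fd_\alpha\cO_{H'}\subseteq Q_{1-|\alpha|}$ by \eqref{taylor}. On the scheme $\wt X$ attached to this center we have three kinds of logarithmic derivations:
\begin{itemize}
\item the derivations $\wt\partial_i$, which extend $s^{\ell w_i}\partial_i$, kill $e$ and are dual to $t'$;
\item the elements of $\cD$, extended so as to kill $e$ and $t'$;
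\item the vector field $\eta$ of the $\Gm$-action.
\end{itemize}
Dividing \eqref{contact} by $s^{\ell w_j}$ shows that $t'$, $\wt\partial$ and $\wt f_j=s^{-\ell}f_j$ form a contact system of type $a$ for $\wt\cI$.

On $\wt H=V(t')$ put $\wt\fd_\alpha=s^{-\ell(1-|\alpha|)}\fd_\alpha\cO_{\wt H}$ and $\wt\fd=s^{-\ell N}\fd\cO_{\wt H}$. The ideal $\wt\fd_\alpha$ is generated by the iterated $\cD$-derivatives of the elements $(\wt\partial^\alpha\wt f)|_{\wt H}$, where $f\in\cI$. Both $\cD$ and $\eta$ preserve $(t')$ and $\wt\fd_\alpha$.

\begin{lemma}\label{formallem}
If the integral closure of $\fd\cO_{H'}$ is monomial, then $X'$ carries a center $(t^a,Q)$ with support $\{\inv_{\cI'}=a\}$ which is good at all points of its support.
\end{lemma}
\begin{proof}
Write the integral closure locally as $Q_N$. This determines $Q$ along $H'$, and hence a center. It is admissible by \eqref{taylor}. The ideal $Q_N$ generates $(s^{\ell N})$ on $\wt H$, and so does its reduction $\fd$. Thus $\wt\fd=(1)$.

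Suppose that $\inv_{\wt\cI}(\wt x)=a$. By \eqref{bound}, $\wt x\in\wt H$, and the elements $\wt\partial^\alpha\wt f$ with $|\alpha|<1$ map to zero in $F_{\wt x}/(t')$. So do their $\cD$-derivatives, by \S\ref{fibsec}. This contradicts $\wt\fd=(1)$. Hence $\inv_{\wt\cI}<a$ everywhere. In particular $\inv_{\cI'}<a$ off the support, while $\inv_{\cI'}=a$ on it.
\end{proof}

\section{Non-embedded centers}
In this section $g\colon Z\to B$ is arbitrary. We write $a(z)=a(F_z)$.

\subsection{Admissibility}

\subsubsection{Presentations}
A \emph{presentation} of $Z$ is a diagram $Z\leftarrow Y\subseteq X$, where $Y\to Z$ is strict and regular, $X$ is a scheme logarithmically regular over $B$, and $Y=V(\cI)$ is a strict closed subscheme. Given a chart $Z\to S$ and a geometric point $z$, the factorization of \S\ref{regsec} gives a \emph{formal presentation}: $Y=\Spec\wh\cO_z$, the scheme $X$ is complete local, and $X\to S$ is regular. If $x\in Y$ lies over $z$, then by Lemma~\ref{liftlem}
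\begin{equation}\label{compare}
\inv_\cI(x)=(1^{m(x)},a(z)),
\end{equation}
where $m(x)$ is the dimension of the image of $\cI$ in the cotangent space of $F_x$.

\subsubsection{Admissible centers}
Let $(t^a,Q)$ be a precenter on $Z$ with all $a_i>1$, and let $z$ be a point of its support. Given a chart, the precenter is pulled back from a tautological one on $S\times\bA^k$. Let $\Delta\subseteq S\times\bA^k$ be the zero scheme of the ideal $J_1$ of the latter. We say that $(t^a,Q)$ is \emph{admissible} at $z$ if the following equivalent conditions hold.

\begin{lemma}\label{admlem}
The following are equivalent.

(a) For some chart, or equivalently for every neat chart, $Z_\Delta\to\Delta$ is regular at $z$.

(b) For some, or equivalently every, presentation and point $x$ over $z$, there are $m$ elements $t_0\subset\cI_x$ such that $(t_0,t)$ are parameters at $x$, and the precenter $(t_0,t^a,Q)$ of type $(1^m,a)$ is $\cI$-admissible at $x$. Here $t$ is lifted to $X$ arbitrarily.
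\end{lemma}
\begin{proof}
Consider a chart and a presentation such that the chart extends to a morphism $X\to S$ regular at $x$. For a neat chart any presentation will do, and for any chart the formal one will.

Assume that $Z_\Delta\to\Delta$ is regular at $z$. As $a_i>1$, the $t_i$ are independent in the cotangent space of the fiber of $\Delta\to S$, and hence in those of $Y\to S$ and $X\to S$. So $X\to S\times\bA^k$ is regular at $x$. Both $Y_\Delta$ and $X_\Delta$ are then regular over $\Delta$ at $x$. Therefore $Y_\Delta$ is cut out in $X_\Delta$ by elements $t_0\subset\cI$ for which $X\to S\times\bA^{m+k}$ is regular at $x$. This gives (b).

Conversely, assume (b) and take a neat chart. Then $Y_\Delta=X_\Delta\cap V(t_0)$ is regular over $\Delta$ at $x$, and this descends along the flat morphism $Y\to Z$.
\end{proof}

\subsubsection{Lifts}\label{liftsec}
In (b) we have $m=m(x)$, and $t_0$ works at all generizations of $x$ in the support. A center on $Z$ is \emph{admissible} if it is so at all points of its support. For such a center $m(x)$ is locally constant along the support, so a choice of $t_0$ works in a neighborhood. By Lemma~\ref{replem}, the precenters $(t_0,t^a,Q)$ glue to an $\cI$-admissible submonomial center on $X$. We call it the \emph{lift}.

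\subsection{Transforms}

\begin{lemma}\label{translem}
Let $J$ be an admissible center on $Z$.

(i) For any presentation, $\wt Z\times_ZY=V(\wt\cI)\subseteq\wt X$, where $\wt X$ is attached to the lift. So the blow up of the lift gives presentations of $\Bl_J(Z)$.

(ii) In a regular square the pullback $J'$ is admissible, and $\Bl_{J'}(Z')=\Bl_J(Z)\times_ZZ'$.
\end{lemma}
\begin{proof}
Both claims are local at a point $z$ of the support.

(i) Put $X_1=V(t_0)$ and $\cI_1=\cI|_{X_1}$. Then $Y^+$ is cut out in $\wt X_1=V(t'_0)$ by $s^\ell\wt\cI_1$. Since $s$ is not a zero divisor on $\wt X_1$, the annihilator of $s^\ell$ on $Y^+$ is generated by $\wt\cI_1$. Annihilators commute with the flat base change $Y\to Z$, and $t'_0\subset\wt\cI$.

(ii) Take $S$ and $S'$ as in Lemma~\ref{squarelem}. Then $\Delta'$ maps to $\Delta$, so condition (a) of Lemma~\ref{admlem} pulls back.

Let $A$ be the ring of $S\times\bA^k$ and $\fa$ the ideal of $\Delta$. Write $\cO_z=G/G_1$ with $G$ a free $A$-module. Since $\cO_z/\fa\cO_z$ is flat over $A/\fa$, the map $G_1/(G_1\cap\fa G)\to G/\fa G$ is universally injective. Let $A'$ be an $A$-algebra with a non-zero-divisor $h$ such that $\fa A'\subseteq hA'$. Tensoring the above map with $A'/h$ shows that the annihilator of $h$ in $\cO_z\otimes_AA'$ is generated by the elements $v/h$ with $v\in G_1\cap\fa G$.

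Apply this with $h=s^\ell$ to $(S\times\bA^k)^+$ and to $(S'\times\bA^k)^+$. The annihilators have the same generators. As $Z'\to Z\times_SS'$ is flat at $z'$, the ideal of $\wt Z$ in $Z^+$ pulls back to the ideal of $\wt Z'$ in $Z'^+$.
\end{proof}

\subsubsection{Good centers}\label{goodsec}
Let $J$ be admissible at $z$, of type $a$, and let $\wt z\in Z^+$ lie over $z$. In the notation of the last proof, $Y^+$ contains the divisor $s=0$ of $\wt X_1$. So the two have the same logarithmic fibers over the support, and $F_{Z^+,\wt z}$ is regular. By \eqref{compare} and Lemma~\ref{liftlem}, the lift of $J$ is good at a point over $z$ if and only if
\begin{equation}\label{good}
a=a(z),\quad\text{and}\quad\inv\big(\Ann(s^\ell)\,F_{Z^+,\wt z}\big)<a\ \text{ for all $\wt z\in Z^+$ over $z$}.
\end{equation}
In this case we say that $J$ is \emph{good} at $z$. A center is \emph{good} if it is admissible and good at all points of its support. It is \emph{trivial} at $z$ if $k=0$ and $Q=\emptyset$. The locus where a center is trivial is open and closed in $Z$, and the blow up deletes it.

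\begin{proposition}\label{goodprop}
(i) Good centers pull back to good centers in regular squares.

(ii) Two good centers coincide near any common point of their supports.

(iii) A good center is trivial at a point $z$ of its support if and only if $z\in Z_\reg$.
\end{proposition}
\begin{proof}
Condition \eqref{good} pulls back by Lemmas \ref{squarelem} and \ref{translem}. This gives (i). In (ii), Lemma~\ref{uniquelem} and faithful flatness show that the stalks agree. This amounts to finitely many conditions, namely the equality of the polyhedra and the relations $\hat t_i\in J_{w_i}$, $t_i\in\hat J_{w_i}$. They persist in a neighborhood. Finally, the trivial precenter is admissible at $z$ exactly when $z\in Z_\reg$, and then it is good at $z$. So (iii) follows from Lemma~\ref{uniquelem}.
\end{proof}

\section{The methods}\label{methodsec}

\subsection{Principalization}
Given $f$ and $\cI\ne(1)$, look for a good center on $Z=V(\cI)$ whose support is the maximum locus of $\inv_\cI$. There is at most one. Blow up its lift to $X$, replace $\cI$ by its controlled transform, and repeat. The method $\cF$ succeeds if the unit ideal is reached after finitely many steps, and fails otherwise. Components on which $\cI=0$ are deleted on the way. On success, $\cI\cO_{X_n}$ is a product of powers of the exceptional ideals.

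The invariant, good centers, lifts and blow ups are compatible with regular squares, and the preimage of the maximum locus is either the maximum locus or empty. This proves parts (ii) and (iii) of Theorem~\ref{princth}. In (iv), $X$ and $\overline X$ present the same $Z$, and the invariants differ by a constant number of initial ones. So the same centers on $Z$ are chosen, and their lifts are related as claimed.

\subsection{Desingularization}
A \emph{complete sequence} for $Z$ is a sequence $\emptyset=Z_n\to\dots\to Z_0=Z$ of blow ups of good centers. Let $Z_\res$ be the disjoint union of the loci in the $Z_i$ where these centers are trivial. It is proper over $Z$ and logarithmically regular over $B$.

By Proposition~\ref{goodprop}(iii), $Z_\reg$ is the complement of the images of the non-trivial parts of the centers. So it is open, and $Z_\res\to Z$ is an isomorphism over it. Over its complement the logarithmic structure of $Z_\res$ is non-trivial, because some exceptional equation vanishes there. Hence $Z_\reg$ is dense in $Z_\res$.

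\begin{lemma}
The $Z$-stack $Z_\res$ does not depend on the complete sequence.
\end{lemma}
\begin{proof}
Blow ups of disjoint centers commute, so we may assume that all supports are connected and non-empty. Given two sequences, let $J$ be the first center of the second one. By Proposition~\ref{goodprop}(ii), at each step of the first sequence $J$ either equals the current center, or is disjoint from it and survives as a good center. Since $Z_n=\emptyset$, the former happens at some step. We can move that step to the front without changing $Z_\res$. Now use induction on $n$.
\end{proof}

The isomorphism is unique up to a unique $2$-isomorphism, because $Z_\res$ is normal, separated over $Z$, and contains $Z_\reg$ as a dense open substack. We say that $\cR$ succeeds if complete sequences exist \'etale locally on $Z$. The stacks $Z_\res$ then descend to $Z$. Complete sequences and trivial loci pull back in regular squares, which proves parts (ii) and (iii) of Theorem~\ref{desingth}.

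\section{Existence}
In this section $g\colon Z\to B$ is qe.

\subsection{The normalized invariant}

\subsubsection{Codimension functions}
A \emph{codimension function} is a function $\rho\colon|Z|\to\ZZ$ such that $\rho(z)=\rho(z')+\dim\cO_{\overline{\{z'\}},z}$ for all specializations $z'\rightsquigarrow z$ on \'etale charts. By a theorem of Gabber \cite[Expos\'e XIV, \S\S2.2--2.3]{ILO}, a qe scheme is \'etale locally excellent and admits such a function. Until \S\ref{endsec} we assume that $Z$ is excellent, and we fix $\rho$. If $Z_1\to Z$ is of finite type, we use on $Z_1$ the function $\rho(z)-\trdeg(k(z_1)/k(z))$. It is a codimension function by the dimension formula.

For a presentation and a point $x\in Y$ over $z$, define the \emph{virtual codimension}
$$c(x)=\dim\cO_{X,x}-\dim\cO_{Y_z,x}-\rho(z).$$

\begin{lemma}\label{codimlem}
The function $c$ is locally constant on $Y$. It is preserved by blow ups of $B$ and by blow ups of admissible centers.
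\end{lemma}
\begin{proof}
Let $x'\rightsquigarrow x$ lie over $z'\rightsquigarrow z$, and put $W=\overline{\{z'\}}$. The completion of $\cO_{W,z}$ is equidimensional, so $\cO_{Y_W,x}$ is equidimensional by \S\ref{regsec}. It is also catenary. Hence
\begin{align*}
\dim\cO_{X,x}-\dim\cO_{X,x'}&=\dim\cO_{Y_W,x}-\dim\cO_{Y_W,x'}\\
&=\dim\cO_{W,z}+\dim\cO_{Y_z,x}-\dim\cO_{Y_{z'},x'},
\end{align*}
that is, $c(x)=c(x')$.

For either kind of blow up, the new presentation has $Y_1=Y\times_ZZ_1$, and $X_1\to X$ is of finite type and generically \'etale. Let $x_1$ lie over $x$ and $z_1$, and put $i=\trdeg(k(x_1)/k(x))$ and $j=\trdeg(k(z_1)/k(z))$. The three quantities in the definition of $c$ change by $-i$, $j-i$ and $-j$.
\end{proof}

\subsubsection{The definition}
Choose a neat chart at $z$ and set
$$\varepsilon(z)=\dim\cO_{S,p}+\edim F_z-\rho(z),\qquad\inv(z)=(\varepsilon(z),a(z)),$$
with the lexicographic order. On a presentation we have $\dim\cO_{X,x}=\dim\cO_{S,p}+\dim F_{X,x}$ and $m(x)=\dim F_{X,x}-\edim F_z-\dim\cO_{Y_z,x}$. Hence
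$$\varepsilon(z)=c(x)-m(x).$$
So $\varepsilon$ does not depend on the chart. By \eqref{compare}, where $c$ is constant, $\inv$ and $\inv_\cI$ order the points in the same way. It follows that $\inv$ does not increase under generization, is preserved by blow ups of $B$, and drops over the support of a good center. By \S\ref{liftsec}, $\varepsilon$ is locally constant along the support of an admissible center.

\subsection{Openness}
We use the standard criterion: a subset of a noetherian scheme is open if it is stable under generization and, with each point $z$, contains a dense open subset of $\overline{\{z\}}$.

\begin{proposition}\label{uscprop}
For every value $\nu$ the set $\{\inv\le\nu\}$ is open. In particular, $\inv$ attains a maximum on every non-empty subset of $|Z|$.
\end{proposition}
\begin{proof}
We must show that $\inv\le\inv(z)$ on a dense open subset of $W=\overline{\{z\}}$. After \'etale localization there is a chart which is neat along $W$. By \eqref{neatqe} we may assume that $W\to V=\overline{\{p\}}$ is regular. The logarithmic fibers at points of $W$ are the fibers of $Z_V\to V$.

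Let $C=\cO_{Z_V,z}$. Take a minimal presentation $\wh C=l\lb t,y\rb/I$ with a contact system of type $a=a(z)$ as in Lemma~\ref{existlem}. Give the variables $y$ a small positive weight, so that all weights are less than $1$. Then $I$ has weight at least $1$. The components $\phi_j\in l[t]$ of weight $1$ of the $f_j$ satisfy \eqref{contact}, with constant units. These properties survive a change of coordinates of high order, so we may assume that $t$ and $y$ come from $C$.

Lift the non-zero coefficients of the $\phi_j$ to $C$. After shrinking, $(t,y)$ is the ideal of $W$ in $Z_V$, the lifted coefficients are units, and each $\phi_j(t)$ lies in the ideal of $\cO_{Z_V}$ generated by the monomials in $(t,y)$ of weight greater than $1$. Let $\Delta_0\subset\Spec\QQ[t,y]$ be defined by the monomials of weight at least $1$. The morphism $Z_V\to V\times\Spec\QQ[t,y]$ is regular at $z$ over $V\times\Delta_0$. By Lemma~\ref{spreadlem} we may assume the same at every $z_1\in W$.

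Apply Lemma~\ref{admlem} to the fiber at $z_1$. Its completed local ring has a minimal presentation $l_1\lb t,y,v\rb/I_1$ in which $I_1$ has weight at least $1$ in $(t,y)$. Here the number of variables $v$ is the dimension of the local ring of the fiber of $W\to V$ at $z_1$. Since $W\to V$ is flat, this gives $\varepsilon(z_1)=\varepsilon(z)$. Give the variables $v$ positive weights. The components of weight $1$ of elements of $I_1$ then include the specializations of the $\phi_j$, which form a contact system of type $a$. By Lemma~\ref{deglem} and \eqref{bound}, $a(z_1)\le a$.
\end{proof}

\subsubsection{Ready points}
Fix a value $\mu$ with $\inv\le\mu$ on $Z$. A \emph{$\mu$-center} is a good center with support $\{\inv=\mu\}$. On its blow up $\inv<\mu$. A point is \emph{ready} if it has an \'etale neighborhood with a $\mu$-center. All points with $\inv<\mu$ are ready. By Proposition~\ref{goodprop}, the ready points form an open substack carrying a $\mu$-center, and readiness is preserved by blow ups of $B$.

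\begin{lemma}\label{readylem}
If $\inv(z)=\mu$ and some precenter is good at $z$, then $z$ is ready. In particular, all points of $Z_\reg$ are ready.
\end{lemma}
\begin{proof}
The set of points of the support where the precenter is admissible is stable under generization, by Lemma~\ref{admlem}(b). With each point it contains a dense open subset of the closure, by Lemma~\ref{admlem}(a), \eqref{neatqe} and Lemma~\ref{spreadlem}. So after shrinking we have an admissible center $J$, along whose support $\varepsilon$ is constant. On the support $\inv\ge\mu$, and hence $\inv=\mu$.

On the fiber of the proper morphism $\Bl_J(Z)\to Z$ over $z$ we have $\inv<\mu$. Apply Proposition~\ref{uscprop} to $\Bl_J(Z)$, which is qe over $B$. After shrinking $Z$ again, $\inv<\mu$ on the whole blow up. Thus $J$ is a $\mu$-center.
\end{proof}

\subsection{The local step}

\subsubsection{Setting}\label{localsec}
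Let $Z$ be a scheme and $z$ a geometric point with $\inv(z)=\mu$. Choose a neat chart $S$ and a formal presentation $Y=\Spec\wh\cO_z\subseteq X=\Spec R$. Let $a$ be the value of $\inv_\cI$ at the closed point, and let $t$, $H$, $\cD$ and $\fd$ be as in \S\ref{coefsec}. We assume given a blow up $B'\to B$ such that \emph{every point of $Z'=Z\times_BB'$ over a proper generization of $z$ is ready}.

The derivations of $R$ need not compute the invariant at non-closed points, because they need not separate parameters there. The next proof shows that under (G) they separate those parameters on which the ideal really depends.

\begin{proposition}\label{keyprop}
The integral closure of $\fd\cO_{H'}$ is monomial at every point $x\in H'$ which does not lie over the closed point of $X$.
\end{proposition}
\begin{proof}
{\sc Reduction to the blow up.} If $x\notin Y'$, then $\fd_0$ is the unit ideal at $x$. Otherwise the image of $x$ in $Z'$ has an \'etale neighborhood $U$ with a $\mu$-center. Replace $X'$ by the localization at $x$ of a small \'etale neighborhood. If $x$ lies over the support, the lift of the center is $(t^a,Q)$ for some $Q$, by Lemma~\ref{keylem}. If not, take $Q\ni0$, so that $\wt X=X'\times\Gm$. In both cases $\wt Y=V(\wt\cI)\subseteq\wt X$ is a presentation of $\wt U$, and $\inv_{\wt\cI}<a$ everywhere.

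If $Q=\emptyset$, then $\fd\cO_{H'}=0$. Otherwise it suffices to show that $\wt\fd=(1)$. Indeed, $\fd$ and $Q_N$ then generate the same ideal on the modification $[\wt H/\Gm]$ of $H'$, and so have the same integral closure. Suppose, to the contrary, that $\wt\fd$ vanishes at $\wt x\in\wt H$. Then all $\wt\fd_\alpha$ vanish there. In particular $\wt x\in\wt Y$; let $\wt z\in\wt U$ be its image.

{\sc Bounded derivations.} After \'etale localization, choose a chart $\wt U\to\wt S$ over $B'$ which is neat at $\wt z$, and extend it to $\wt X$. Let $\wt p$ be the image of $\wt z$. Let $A$ be the local ring at $\wt x$ of the fiber of $\wt X\to\wt S$, and let $\fp\subset A$ be the ideal of the fiber of $\wt Y\to\wt U$. Both $A$ and $A/\fp$ are regular, so $\fp$ is generated by parameters $y_1,\dots,y_c$. The field $\kappa=k(\wt x)$ is finitely generated over $R$. So it embeds in a field $K$ in such a way that $R\to D$ is local \cite[II, 7.1.7]{EGA}.

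Lemma~\ref{tangentlem} gives derivations $\theta_i\colon A\to K$ which are dual to $y$ and bounded on $R$. By \eqref{neatqe} and (G), the restriction of $\theta_i$ to $k(\wt p)$ extends to a derivation $\theta'_i$ of $k(\wt z)$ bounded on $\cO_{Z,z}$. By \S\ref{regsec}, the restriction of $\theta_i'$ to $\cO_{Z,z}$ extends to a bounded derivation of $\cO_Y$. Now $A/\fp$ is a local ring of a scheme \'etale over $Y\times_Z\Spec k(\wt z)$. Hence $\theta'_i$ extends to a derivation of $A/\fp$ bounded on $R$. The differences $\theta_i-\theta'_i$ are $k(\wt p)$-linear. So they define logarithmic $B'$-derivations $\cO_{\wt X,\wt x}\to K$ which are dual to $y$ and bounded on $R$.

Subtracting from such a derivation a combination of $\eta$ and the $\wt\partial_j$, we can make it kill $e$ and $t'$. By Lemma~\ref{denselem}, what remains is a convergent combination of elements of $\cD$. It follows that no non-zero $K$-linear combination of the $dy_j$ is killed by all of $\wt\partial$, $\eta$ and $\cD$. Thus there are $\delta_1,\dots,\delta_r\in\cD\cup\{\eta\}$ such that the Jacobian matrix of $y$ with respect to $(\wt\partial,\delta)$ has rank $c$ at $\wt x$.

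{\sc Taylor expansion.} Define $\Theta\colon\cO_{\wt X,\wt x}\to\kappa\lb\tau_1,\dots,\tau_k,\sigma_1,\dots,\sigma_r\rb$ by
$$\Theta(h)=\sum_{\alpha,\beta}\big(\delta_r^{\beta_r}\cdots\delta_1^{\beta_1}\wt\partial^\alpha h\big)(\wt x)\,\frac{\tau^\alpha\sigma^\beta}{\alpha!\,\beta!}.$$
This is a composition of exponentials of derivations with evaluation at $\wt x$, hence a local ring homomorphism. It factors through $\wh A$ by \S\ref{fibsec}, and it takes $y$ to parameters. For $f\in\cI$ and $|\alpha|<1$, the coefficient of $\tau^\alpha\sigma^\beta$ in $\Theta(\wt f)$ is the value at $\wt x$ of an element of $\wt\fd_\alpha$, and so is zero. Hence the ideal generated by $\Theta(\wt\cI)$ has invariant at least $a$.

On the other hand, $A/\wt\cI A$ is regular over the local ring at $\wt z$ of the fiber of $\wt U\to\wt S$. Lemma~\ref{liftlem} gives a regular homomorphism $A_0\to\wh A$ with $\fm_{A_0}\wh A=\fp\wh A$ and $\wt\cI\wh A=I_0\wh A$. The composition $A_0\to\kappa\lb\tau,\sigma\rb$ takes a regular system of parameters to parameters, so it is regular too. Therefore
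$$\inv_{\wt\cI}(\wt x)=\inv(I_0)=\inv\big(\Theta(\wt\cI)\,\kappa\lb\tau,\sigma\rb\big)\ge a,$$
a contradiction.
\end{proof}

\begin{proposition}\label{monomprop}
There is a blow up $B''\to B'$ such that the integral closure of $\fd\cO_{H''}$ is monomial. If $B$ is a scheme, it can be taken logarithmically \'etale over $B\smallsetminus\overline{\{g(z)\}}$.
\end{proposition}
\begin{proof}
We may assume that $\fd\ne0$. Let $\wh S$ be the spectrum of the completed strictly local ring of $S$ at $p$. By Proposition~\ref{stableprop}, $\fd=\fa\cO_H$ for an ideal $\fa$ on $\wh S$. Logarithmic $B$-derivations of $S$ extend to $H$, and $H\to\wh S$ is faithfully flat. So they preserve $\fa$.

Cover $S'=S\times_BB'$ by finitely many \'etale charts. By Proposition~\ref{keyprop} and quasi-compactness, away from the closed point of $H$ the integral closure of $\fd\cO_{H'}$ is locally given by one of finitely many ideals of the chart monoids. On each chart take a logarithmic blow up with regular source which makes these ideals invertible. Let $S_1$ be the disjoint union of the results, and put $\wh S_1=\wh S\times_SS_1$. An ideal with invertible integral closure equals that closure. So by flat descent, $\fa\cO_{\wh S_1}$ is invertible and monomial off the fiber over $p$.

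Let $\fn$ be the ideal of the closure of the corresponding divisor. It is invertible and monomial, because $\wh S_1$ is regular. Then
$$\fa\cO_{\wh S_1}=\fn\fe,$$
where $\fe$ contains a power of $\fm_p$ and is stable under logarithmic $B'$-derivations of $S_1$. Hence, after replacing $S$ by an \'etale neighborhood of $p$, the ideal $\fe$ is the pullback of an ideal $\fe_1$ on $S_1$ whose zero locus lies over $\overline{\{p\}}$. Replace $\fe_1$ by the smallest stable ideal containing it; this does not change its pullback.

Apply Theorem~\ref{monomth} to $S_1\to B'$ and $\fe_1$. After the resulting blow up, $\fd$ is monomial on $H\times_SS_1\times_{B'}B''$, which is a logarithmic blow up of an \'etale cover of $H''$. The integral closure of $\fd\cO_{H''}$ is then defined by monomial valuations, and so it is monomial.
\end{proof}

\begin{proposition}\label{localprop}
All points of $Z''=Z\times_BB''$ over $z$ are ready.
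\end{proposition}
\begin{proof}
Lemma~\ref{formallem} gives a good center $J=(t^a,Q)$ on $X''$. Put $U=Z''\times_Z\Spec\cO_z$, so that $Y''=U\otimes_{\cO_z}\wh\cO_z$. Off the closed fiber $U$ carries a $\mu$-center $J^\circ$. By Lemma~\ref{uniquelem} its lift agrees with $J$.

Let $\fa_d\subseteq\cO_U$ be the largest extension of $J^\circ_d$. Its formation commutes with flat base change, so for some $n$
$$\fm_z^n\fa_d\cO_{Y''}\subseteq J_d\cO_{Y''}\subseteq\fa_d\cO_{Y''}.$$
Completion does not change $\fa_d/\fm_z^n\fa_d$. Hence each $J_d\cO_{Y''}$ is pulled back from $U$.

Let $z''$ be a point over $z$, viewed also as a point of $Y''$. It has invariant $\mu$, so it lies in the support of $J$. The $t_i$ of weight $1$ lie in $\cI$. By the previous paragraph, each of the other $t_i$ can be changed by an element of $\fm_{z''}J_{w_i}$ so that its restriction to $Y''$ comes from $U$. This does not change $J$, by Lemma~\ref{replem}. The new functions and $Q_{z''}$ define a precenter on an \'etale neighborhood of $z''$ in $Z''$. It is admissible at $z''$ by Lemma~\ref{admlem}(b), and good at $z''$ because $J$ is. Lemma~\ref{readylem} concludes the proof.
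\end{proof}

\subsection{End of the proof}\label{endsec}

\subsubsection{One step}
We claim that a $\mu$-center exists after a blow up of $B$. Given a blow up $B'\to B$, let $\Sigma\subseteq|Z|$ be the image of the set of points of $Z\times_BB'$ which are not ready. It is closed, because $Z\times_BB'\to Z$ is proper. If $z$ is a generic point of $\Sigma$, then $\inv(z)=\mu$, and on an \'etale chart we are in the setting of \S\ref{localsec}. By Proposition~\ref{localprop}, a further blow up replaces $\Sigma$ by a closed subset not containing $z$. The claim follows by noetherian induction.

By Lemma~\ref{readylem} we have $z\notin Z_\reg$. So if $B$ is a scheme, the blow up is logarithmically \'etale outside $\overline{g(Z\smallsetminus Z_\reg)}$.

\subsubsection{Termination}
Set $Z_0=Z$. If $Z_n\ne\emptyset$, let $\mu_n$ be the maximum of $\inv$ on it. Obtain $Z_{n+1}$ by blowing up the base as above, and then the $\mu_n$-center. Thus $\mu_0>\mu_1>\cdots$.

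Suppose that the process is infinite. Let $A_n\subseteq|Z_n|$ be the set where $\inv\ge\mu_i$ for some $i$. It is non-empty, it is closed by Proposition~\ref{uscprop}, and $A_{n+1}$ maps into $A_n$. So the images of the $A_n$ in $Z$ are closed and have a common point $z$. Let $\nu_n$ be the maximum of $\inv$ on the fiber of $Z_n$ over $z$. This sequence does not increase. It does not stabilize either, since $\nu_n\ge\mu_i>\nu_{i+1}$ for some $i$.

A formal presentation $X$ at $z$ induces presentations covering all these fibers. They have the same virtual codimension, by Lemma~\ref{codimlem}, and dimension at most $\dim X$. So we obtain an infinite decreasing sequence of invariants of bounded length, contrary to \S\ref{invsec}.

\subsubsection{Conclusion}
Pull all steps back to the final base $B'$. By Proposition~\ref{goodprop} we obtain a complete sequence for $Z\times_BB'$, in which each non-empty center is supported on the maximum locus of $\inv$. Points over $Z_\reg$ remain logarithmically regular until they are deleted. So $B'\to B$ has the asserted \'etaleness property.

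Applying this to an \'etale cover of $Z$ which is excellent and has a codimension function, we obtain Theorem~\ref{desingth}(i). For Theorem~\ref{princth}(i), take $Z=V(\cI)$ and $\rho(x)=\dim\cO_{X,x}$. Here $Z$ is excellent, because $X$ is Cohen--Macaulay. We have $c=0$ throughout, so the maximum loci of $\inv$ and $\inv_\cI$ agree, and the sequence just constructed is the one prescribed by $\cF$. \qed

\section{Necessity and examples}

\subsection{Proof of Theorem \ref{necth}}
The implication (a)$\Rightarrow$(b) follows from Theorem~\ref{princth}, and (b)$\Rightarrow$(c) is clear. For a valuation $v$ on $X$, let $k(v)$ be its residue field and $v_B$ its restriction to $B$.

\begin{lemma}\label{reeslem}
Suppose that (c) holds for an ideal $\cI$. Let $v$ be a Rees valuation of $\cI$, or the trivial valuation on a component of $X$. Then $k(v)/k(v_B)$ is a qe pair.
\end{lemma}
\begin{proof}
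After a logarithmic blow up, $\cI\cO_{X'}$ is invertible. So $X'$ dominates the normalized blow up of $\cI$. The center $\xi$ of $v$ on $X'$ is then a generic point of the boundary divisor, or of $X'$ if $v$ is trivial.

Let $x$ be a specialization of $\xi$. Let $U\to S$ be a neat chart over $B'$ on an \'etale neighborhood of $x$, and let $\xi_U$ be a preimage of $\xi$ specializing to $x$. Denote its image by $p\in S$, and put $V=\overline{\{p\}}$. The morphism $U\to S$ is strict, and is regular at $x$ and hence at $\xi_U$. So $p$ has the same codimension as $\xi_U$, and the local ring of $U\times_SV$ at $\xi_U$ is the field $k(\xi_U)$. We have finitely generated extensions $k(v_B)\subseteq k(p)$ and $k(v)\subseteq k(\xi_U)$.

Take first $x=\xi$. The chart is neat on a dense open subset of $\overline{\{\xi_U\}}$, so $\overline{\{\xi_U\}}\to V$ is regular on a dense open subset. As in Lemma~\ref{pairlem}, this gives (J).

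Next take an arc. By properness, after enlarging $K$ it lifts to $X'$ with generic point $\xi$. Let $x$ be its center, and lift the arc further to $U$. A bounded derivation of $k(v_B)$ extends to $k(p)$. It then extends boundedly to $k(\xi_U)$ by \S\ref{regsec}, because $U\times_SV\to V$ is regular at $x$. Restricting to $k(v)$ gives (G).
\end{proof}

Assume (c). Consider a test square and a point $z_1\in Z_1$, with images $w\in X_1=X\times_BB_1$ and $b_1\in B_1$. The morphism $X_1\to B_1$ is logarithmically regular, so it takes generic points to generic points. Hence $X_1\to X$ is generically \'etale. Choose a divisorial valuation $v_1$ on $X_1$ centered at $w$, or the trivial one if $w$ is generic.

Its restriction $v$ to $X$ is trivial or divisorial. In the latter case it is a Rees valuation of some ideal. By Lemma~\ref{reeslem}, $k(v)/k(v_B)$ is qe. The residue fields of $v_1$ and of its restriction to $B_1$ are finite over $k(v)$ and $k(v_B)$, and finitely generated over $k(w)$ and $k(b_1)$. By Lemma~\ref{pairlem}, $k(w)/k(b_1)$ is qe, and so is $k(z_1)/k(b_1)$. This proves (a). \qed

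\begin{example}\label{arcex}
Let $X=\Spec\QQ\lb x\rb[y]$, $B=\Spec\QQ[x,y]$ and $\cI=(y-e^x)$. The pair attached to the divisor $V(\cI)$ is $\QQ(\!(x)\!)/\QQ(x,e^x)$. It violates (G), because a bounded derivation of $\QQ(\!(x)\!)$ which kills $x$ is zero. By Lemma~\ref{reeslem}, $\cI$ cannot be principalized.

Yet each stalk of the sheaf of relative derivations is abundant. Along $x=0$ the fibers and the residue extensions are trivial. Off $x=0$ the morphism is a ground field extension followed by a localization. Here the differential saturation of $\cI$ is not quasi-coherent.
\end{example}

\subsection{Proof of Theorem \ref{baseth}}
The positive assertions are contained in Proposition~\ref{exprop}.

\subsubsection{Other bases}
Suppose that $B$ is not semilocal of dimension at most one. It then has an integral affine open subscheme $\Spec A$ with infinitely many primes $\fp_1,\fp_2,\dots$ of height one. On $\operatorname{Frac}(A)(x_1,x_2,\dots)$ define discrete valuations
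$$v_i\Big(\sum c_\beta x^\beta\Big)=\min_\beta\big(2\operatorname{ord}_{\fp_i}(c_\beta)+\beta_i\big),$$
and let $C\supset A$ be the intersection of their rings. A non-zero element has $v_i=0$ for almost all $i$. Also $v_i(x_i)=1$, and $v_i(x_j)=0$ for $j\ne i$. So $C$ is factorial, with primes $x_i$. If $h_1,h_2\in C$ are non-zero and coprime, then $h_1+x_nh_2$ is a unit for large $n$. Hence $C$ is a principal ideal domain, and it is excellent because the characteristic is zero.

Give $Z=\Spec C$ the logarithmic structure induced from $B$. The morphism $Z\to B$ is regular at the generic point and ramified at every closed point, so it is not regular on any non-empty open subset. If it became logarithmically regular after modifications, it would be regular on such a subset. This proves (i).

\subsubsection{Power series rings}
For $n\ge3$ we use Osgood's example \cite{Os}, which also obstructs global monomialization in \cite[\S2]{BB}. Let $W$ be defined by
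$$x_2=x_1y_1,\qquad x_3=x_1y_1e^{y_1},\qquad x_4=\dots=x_n=y_2=\dots=y_m=0.$$
Then $W=\Spec k\lb x_1,y_1\rb$. It dominates $V=\Spec k\lb x_1,x_2,x_3\rb$, because no non-zero form vanishes at $(1,y_1,y_1e^{y_1})$. A curve in $W$ is either contracted to the closed point or finite over its image. So every point of height one maps to a point of height at least two, and $W\to V$ is not flat there. Every non-empty open subset of $W$ contains such a point. Thus (J) fails, which proves (ii). \qed

\end{document}
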